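\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\adj}{adj}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\eps{\varepsilon}
\newcommand\car{\mathbf 1}
\newcommand\cA{\mathcal A}
\newcommand\cG{\mathcal G}
\newcommand\cW{\mathcal W}

\begin{document}

\title[Poisson statistics for many-body levels]
{Enhanced Wegner and Minami estimates in Fock space and Poisson statistics for the many-body levels of Anderson insulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ fermions in a cube of $\Z^d$ whose one-particle Hamiltonian is the discrete Anderson model. We describe the $N$-body eigenvalues on the scale of their mean spacing, which at positive density is exponentially small in the volume. At large disorder, in any dimension and at any filling, we prove that
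\begin{itemize}
\item the local statistics are Poisson at every energy density inside the spectrum;
\item consecutive spacings of the unfolded levels become independent and exponentially distributed.
\end{itemize}
In dimension $1$, this gives Poisson level statistics for the XY spin chain in a strong random field. For a dilute gas, one-particle localization suffices. If the gas is dilute enough, the law of the spacings is unchanged by a finite range interaction of any strength.
\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of a single particle in the localized regime have Poisson statistics. This goes back to Molchanov \cite{Mo} and Minami \cite{Mi}. Germinet and Klopp \cite{GK1,GK2,Kl2} extended the result to unfolded eigenvalues and to level spacings; see \cite{Han} for recent progress on singular potentials.

The same behavior is expected of the levels of a localized many-body system. Since \cite{OH}, it has been a standard numerical test for many-body localization. The basic example is the Anderson insulator, that is, free fermions at positive density in a random potential. In dimension $1$, it is equivalent to the XY chain in a random field. Many signatures of localization have been established for this model \cite{HSS,ANSS}. Poisson statistics agree with the Berry--Tabor heuristics \cite{BT} and were observed numerically for quadratic Fermi operators in \cite{CMM}, where the Gaussian form of the level density is proved. We know of no earlier proof of Poisson statistics for the Anderson insulator, at any nonzero value of the hopping.

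The closest rigorous results concern other models. Poisson statistics are known for classical random Hamiltonians, including signed sums of independent variables, which correspond to zero hopping \cite{BCMN,BK}. They are also known for tensor products of independent unitary matrices \cite{TSKZZ}, and for the quantum sun model, whose couplings decay exponentially along the chain \cite{DH}. In Imbrie's work on interacting chains \cite{Im}, an estimate on small level spacings is a hypothesis.

The difficulty is that $n$ random variables must govern exponentially many levels. Each variable is a perturbation of exponentially large rank, so Minami's argument does not apply. Approximating one-particle eigenvalues by those of small independent boxes creates errors much larger than the level spacing. Finally, away from the center of the spectrum, the level density is exponentially smaller than the dimension of the Hilbert space.

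For one particle, the last difficulty arises at spectral edges. Germinet and Klopp overcame it in \cite{GK2}. They proved Wegner and Minami estimates in which an interval is measured by its actual spectral weight, and used localization to identify this weight. In the present article we obtain estimates of a similar form in Fock space. A box reduction identifies the weight of intervals of polynomially small length. We then prove Wegner and Minami estimates with this weight, and with constant $1$, on the scale of the level spacing. The passage between the two scales rests on a new estimate: any two distinct many-body eigenstates have quantitatively different particle densities. Poisson statistics follow because a tiny change of the potential moves neighboring levels independently.

\section{Main results}

For a finite set $\Gamma\subset\Z^d$, define on $\ell^2(\Gamma)$
\begin{equation}
(H_\Gamma\psi)(x)=g\sum_{y\in\Gamma,\ y\sim x}\psi(y)+\omega_x\psi(x).
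\end{equation}
Here $g>0$, and $y\sim x$ means that $x$ and $y$ are nearest neighbors. The $\omega_x$ are independent, and their common density $\nu$ has bounded variation and compact support. The uniform law is an example. Large disorder means small $g$.

We use the Wegner and Minami estimates (see \cite{Mi,CGK}): for every interval $J$,
\begin{description}
\item[(W)] $\E[\tr\car_J(H_\Gamma)]\le C|J||\Gamma|$;
\item[(M)] $\E[\tr\car_J(H_\Gamma)(\tr\car_J(H_\Gamma)-1)]\le C(|J||\Gamma|)^2$.
\end{description}
Covering the spectrum by overlapping intervals, one deduces from (M) that
\begin{equation}\label{gap}
\P(H_\Gamma\text{ has two eigenvalues at distance at most }\delta)\le C\delta|\Gamma|^2.
\end{equation}
In particular, the spectrum is almost surely simple. Set
\[
\Theta_\Gamma(x,y)=\sum_\varphi|\varphi(x)\varphi(y)|,
\]
where $\varphi$ runs over a real orthonormal eigenbasis of $H_\Gamma$. A \emph{box} is a product of intervals of $\Z$. Localization will mean the following.
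\begin{description}
\item[(Loc)] There are $C,\mu>0$ such that $\E\,\Theta_\Gamma(x,y)\le Ce^{-\mu|x-y|}$ for all boxes $\Gamma$ and all $x,y\in\Gamma$.
\end{description}
This holds for every $g$ when $d=1$ \cite{KS}. In any dimension, there are $g_1,c,C>0$, depending only on $d$ and $\nu$, such that
\begin{equation}\label{strong}
\E\,\Theta_\Gamma(x,y)\le Cg^{c|x-y|}\qquad\text{for }g\le g_1<1;
\end{equation}
see \cite{Ai} and \cite[Chapters 6 and 7]{AW}.

Let $\Lambda=\{1,\dots,L\}^d$ and $n=|\Lambda|$. Denote by $\eps_1<\dots<\eps_n$ the eigenvalues of $H_\Lambda$ and by $\varphi_1,\dots,\varphi_n$ its eigenfunctions. The $N$-fermion Hamiltonian $\mathbf H_{\Lambda,N}$ is the sum of $N$ copies of $H_\Lambda$, acting on $\bigwedge^N\ell^2(\Lambda)$. This space has dimension $M=\binom nN$. The eigenvectors are the Slater determinants $\Psi_\sigma=\bigwedge_{i\in\sigma}\varphi_i$, where $\sigma\subset\{1,\dots,n\}$ and $|\sigma|=N$. The \emph{level} and the \emph{density profile} of a set $\sigma$ are
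\begin{equation}
E_\sigma=\sum_{i\in\sigma}\eps_i,\qquad \rho_\sigma(x)=\sum_{i\in\sigma}\varphi_i(x)^2=\frac{\partial E_\sigma}{\partial\omega_x}.
\end{equation}
For $d=1$, the Jordan--Wigner transformation identifies $\mathbf H_{\Lambda,N}$ with the restriction to the sector with $N$ up spins of the XY chain
\[
\frac g2\sum_{x=1}^{L-1}(\mathsf X_x\mathsf X_{x+1}+\mathsf Y_x\mathsf Y_{x+1})+\frac12\sum_{x=1}^L\omega_x(\mathsf Z_x+1),
\]
where $\mathsf X,\mathsf Y,\mathsf Z$ are the Pauli matrices.

\smallskip\noindent
Notation: $|x|$ is the maximum norm, $\Lambda_r(x)=\{y\in\Z^d;\ |y-x|\le r\}$, and $\|\cdot\|$ is the Euclidean or operator norm. The positive constants $c,C$ may change from line to line, and $a\asymp b$ stands for $cb\le a\le Cb$. Limits are taken as $L\to\infty$, with $g$ fixed.

\subsection{Separation of the density profiles}

Our basic estimate is

\begin{Th}\label{Tprof}
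There exist $g_0>0$ and $C_0$, depending only on $d$ and $\nu$, with the following property. For $0<g\le g_0$ and $L$ large, with probability at least $1-ne^{-\log^2n}$,
\begin{equation}\label{sep}
\max_{x\in\Lambda}|\rho_\sigma(x)-\rho_{\sigma'}(x)|\ge\kappa:=\exp(-\log^{C_0}n)
\end{equation}
for all distinct $\sigma,\sigma'\subset\{1,\dots,n\}$.
\end{Th}

\noindent
Klopp's decorrelation estimates \cite{Kl1} compare the gradients of two eigenvalues, in dimension $1$ or at distant energies. Theorem~\ref{Tprof} controls all $3^n-1$ nontrivial signed sums of eigenvalues at once.

From now on, fix $\alpha\in(0,1/2)$ and let $N$ depend on $L$. We consider two regimes:
\begin{description}
\item[(A)] $g\le g_0$ and $n^\alpha\le N\le(1-\alpha)n$;
\item[(B)] (Loc) holds and $n^\alpha\le N\le n^{1-\alpha}$.
\end{description}

\subsection{Local level statistics}

We measure energies with the level density on a polynomial scale,
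\begin{equation}
D(E)=\frac n2\,\#\{\sigma;\ |\sigma|=N,\ |E_\sigma-E|\le1/n\}.
\end{equation}
Its asymptotics are given in Lemma~\ref{Lcount}. Let $q$ be the quantile function of the one-particle density of states. For a filling $r\in(0,1)$, the extreme energies per particle are
\[
\mathsf e_-(r)=\frac1r\int_0^rq(u)\,du,\qquad \mathsf e_+(r)=\frac1r\int_{1-r}^1q(u)\,du.
\]
We define $\mathsf e_\pm(0)$ by continuity.

\begin{Th}\label{Tlocal}
Assume (A) or (B), and $N/n\to r$. Let $E=E_L$ be deterministic energies such that $E/N$ converges to a point of $(\mathsf e_-(r),\mathsf e_+(r))$. Then the point process
\[
\sum_{|\sigma|=N}\delta_{D(E)(E_\sigma-E)}
\]
converges in law to the Poisson process of intensity $1$ on $\R$.
\end{Th}

\noindent
The theorem covers every nonzero temperature, positive, negative or infinite. The threshold $g_0$ depends neither on the temperature nor on the filling.

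\subsection{Ergodicity and level spacings}

List the levels as $E_1\le\dots\le E_M$. Let $\Phi$ be the standard normal distribution function, and set
\[
m=\frac Nn\tr H_\Lambda,\qquad \varsigma^2=\frac Nn\Big(1-\frac Nn\Big)\tr\Big(H_\Lambda-\frac mN\Big)^2 .
\]
The unfolded levels and their spacings are
\begin{equation}\label{unfold}
\widehat E_j=M\,\Phi\Big(\frac{E_j-m}{\varsigma}\Big),\qquad s_j=\widehat E_{j+1}-\widehat E_j .
\end{equation}
For fixed $\omega$, let $\mathcal P_\omega$ be the law of $\sum_j\delta_{\widehat E_j-Mt}$ when $t$ is uniform in $[0,1]$.

\begin{Th}\label{Tspace}
Assume (A) or (B).
\begin{enumerate}
\item In probability, $\mathcal P_\omega$ converges weakly to the law of the Poisson process of intensity $1$.
\item For $k\ge1$ and $F$ bounded and continuous on $[0,\infty)^k$, in probability,
\begin{equation}\label{spacing}
\frac1M\sum_{j=1}^{M-k}F(s_j,\dots,s_{j+k-1})\longrightarrow\int_{[0,\infty)^k}F(s)\,e^{-s_1-\dots-s_k}\,ds .
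\end{equation}
\end{enumerate}
\end{Th}

\noindent
This is a many-body counterpart of results of \cite{GK1,GK2,Kl2}. It implies that the average of the gap ratio $\min(s_j,s_{j+1})/\max(s_j,s_{j+1})$ tends to $2\log2-1$, the value used in \cite{OH} to recognize a localized phase.

\subsection{The interacting dilute gas}

Let $W:\Z^d\to\R$ have finite support. Set $\mathbf W=\sum_{x\ne y}W(x-y)\mathbf n_x\mathbf n_y$, where $\mathbf n_x$ is the occupation number of the site $x$.

\begin{Th}\label{Tint}
Assume (Loc) and $n^\alpha\le N\le n^{1/(d+2)-\alpha}$. Then \eqref{spacing} holds for the eigenvalues of $\mathbf H_{\Lambda,N}+\mathbf W$, unfolded by the map in \eqref{unfold}.
\end{Th}

\noindent
No smallness of $W$ is required. The proof does not use multi-particle localization, which \cite{AW2,CS} establish for a fixed number of particles.

\begin{Rem}
At positive density, our results require large disorder and no interaction. We do not treat the weakly disordered XY chain at half filling, nor the XXZ chain at positive density. Large disorder is used only to obtain (Loc) and to start the induction in Section~\ref{Sind}.
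\end{Rem}

Section~\ref{Sbox} proves Theorem~\ref{Tprof} and its substitute in regime (B). Section~\ref{SWM} contains the Wegner and Minami estimates for many-body levels. Theorems~\ref{Tlocal}, \ref{Tspace} and~\ref{Tint} are derived in Section~\ref{Sappl}.

\section{Box reduction and separation of the density profiles}\label{Sbox}

In this section, constants depend only on $d$, $\nu$, an upper bound for $g$, and the constants in (Loc). The same goes for the meaning of ``large''. By \eqref{strong}, all of them are uniform in $g\le g_1$.

For a box $\Gamma$, let $\cA(\Gamma)$ be the set of operators
\[
A=\sum_\varphi a_\varphi|\varphi\rangle\langle\varphi|,\qquad a_\varphi\in\{-1,0,1\},
\]
where $\varphi$ runs over the eigenbasis of $H_\Gamma$. Such an $A$ commutes with $H_\Gamma$, and it satisfies $A^3=A$ and $|A(y,z)|\le\Theta_\Gamma(y,z)$. A difference $\rho_\sigma-\rho_{\sigma'}$ is the diagonal of an element of $\cA(\Lambda)$. We must therefore show that an element with a very small diagonal vanishes.

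An \emph{$\ell$-box} is a box each of whose sides has at least $\ell$ points. For every eigenfunction $\varphi$, we choose a point where $|\varphi|$ is maximal and call it the \emph{center} of $\varphi$.

\subsection{Reduction to a smaller box}

We first need a version for $\cA(\Gamma)$ of the box reduction of \cite{GK1,GK2}.

\begin{Le}\label{Ltransfer}
Assume (Loc). Let $\ell$ be a large integer, $\Gamma$ a box, $x\in\Gamma$ and $\Gamma'=\Gamma\cap\Lambda_{3\ell}(x)$. With probability at least $1-e^{-c\ell}$, for every $A\in\cA(\Gamma)$ there is $A'\in\cA(\Gamma')$ such that
\[
\max_{y\in\Gamma\cap\Lambda_\ell(x)}\|(A-A')\delta_y\|\le e^{-c\ell},\qquad \rank A'\le2\sum_{y\in\Gamma'}\|A\delta_y\|^2 .
\]
\end{Le}

\begin{proof}
Set $\theta=e^{-\mu\ell/8}$. By (Loc), Markov's inequality and \eqref{gap}, the following hold with the stated probability:
\begin{itemize}
\item the sums of $\Theta_\Gamma(y,z)$ and of $\Theta_{\Gamma'}(y,z)$ over $y\in\Gamma'$ and $|z-y|\ge\ell$ are at most $\theta^4$;
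\item the eigenvalues of $H_{\Gamma'}$ are at least $\theta$ apart.
\end{itemize}
Call an eigenfunction $\psi$ of $H_{\Gamma'}$ relevant if $|\psi(y)|\ge\theta$ for some $y\in\Lambda_\ell(x)$. Let $\psi$ be relevant, with eigenvalue $\eps$. Its norm outside $\Lambda_{2\ell}(x)$ is at most $\theta^3$. Hence
\[
\|(H_\Gamma-\eps)A\psi\|\le\|(H_\Gamma-\eps)\psi\|\le C\theta^3,\qquad\|\car_{\Gamma\setminus\Gamma'}A\psi\|\le\theta^3+\theta^4 .
\]
It follows that $\|(H_{\Gamma'}-\eps)\car_{\Gamma'}A\psi\|\le C\theta^3$. The separation of the eigenvalues then gives $\|A\psi-b\psi\|\le C\theta^2$, with $b=\langle\psi,A\psi\rangle$. Since $A^3=A$, we have $|b^3-b|\le C\theta^2$. So $\|A\psi-a_\psi\psi\|\le C\theta^2$ for some $a_\psi\in\{-1,0,1\}$.

Put $a_\psi=0$ if $\psi$ is not relevant, and let $A'=\sum_\psi a_\psi|\psi\rangle\langle\psi|$. For $y\in\Gamma\cap\Lambda_\ell(x)$, the expansion $\delta_y=\sum_\psi\psi(y)\psi$ gives $\|(A-A')\delta_y\|\le C|\Gamma'|\theta$. If $a_\psi\neq0$, then $\|A\psi\|^2\ge1/2$. Summing over $\psi$ yields the bound on the rank.
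\end{proof}

\subsection{The tails of a few eigenfunctions do not cancel}

For a real polynomial $F$, let $|F|_1$ be the sum of the moduli of its coefficients. This norm is submultiplicative. If $F$ has degree at most $k\ge1$ and depends on at most $2d+1$ variables, then
\begin{equation}\label{remez}
\P\big(|F(\omega)|<e^{-ks}|F|_1\big)\le Ce^{-s},\qquad s>0 .
\end{equation}
Indeed, fix a cube in $\R^j$ containing the support of the $j$ variables. By the Remez inequality of \cite{BG}, the part of the cube where $|F|<\tau\sup|F|$ has relative volume at most $4j\tau^{1/k}$. Moreover $|F|_1\le C^k\sup|F|$, and $\nu$ is bounded. Sublevel set estimates of this kind were applied to level spacings in \cite{DE}.

For $y\in\Gamma$, let $Y_y$ consist of $y$ and its neighbors in $\Gamma$.

\begin{Le}\label{Ltails}
Let $K$ be a large integer with $g\ge e^{-K}$, and let $\Gamma$ be a box with $2\le|\Gamma|\le e^{K/4}$. With probability at least $1-e^{-K}$, the following holds for all $y\in\Gamma$. If $1\le k\le K$ and $\psi_1,\dots,\psi_k$ are orthonormal eigenfunctions of $H_\Gamma$ with $\|\car_{Y_y}\psi_i\|\le e^{-K^4}$, then, for all signs $a_i=\pm1$,
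\[
\Big|\sum_{i=1}^ka_i\psi_i(y)^2\Big|\ge e^{-K^4}\max_i\psi_i(y)^2 .
\]
\end{Le}

\begin{proof}
Fix $y$, and write $Y=Y_y$, $Y'=Y\setminus\{y\}$ and $T=\car_YH_\Gamma\car_{\Gamma\setminus Y}$. Let $(\tilde\eps_j,\tilde\varphi_j)$ be the eigenpairs of $H_{\Gamma\setminus Y}$. By \eqref{gap}, outside an event of probability $C|\Gamma|^2e^{-2K}$, the $\tilde\eps_j$ are at least $e^{-2K}$ apart. We fix such a potential on $\Gamma\setminus Y$ and use only the randomness of $\omega_Y=(\omega_z)_{z\in Y}$.

\smallskip\noindent\emph{Step 1: a family of rational functions.}
Define
\[
R_j(\eps)=\sum_{l\ne j}\frac{|\tilde\varphi_l\rangle\langle\tilde\varphi_l|}{\tilde\eps_l-\eps},\qquad B_j=H_Y-\tilde\eps_j-TR_j(\tilde\eps_j)T^*,\qquad t_j=T\tilde\varphi_j .
\]
The matrix $B_j-\operatorname{diag}(\omega_Y)$ does not depend on $\omega_Y$, and its norm is at most $Ce^{2K}$. The row of $T$ indexed by $y$ vanishes, so $t_j$ is supported in $Y'$. Let $B_j'$ be the restriction of $B_j$ to $Y'$. Block inversion gives $(B_j^{-1}t_j)(y)=P_j/Q_j$, where
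\begin{gather*}
P_j=-g\langle\car,\adj(B_j')t_j\rangle,\qquad Q_j=\det B_j=\omega_yD_j-G_j,\\
D_j=\det B_j',\qquad G_j=\tilde\eps_jD_j+g^2\langle\car,\adj(B_j')\car\rangle .
\end{gather*}
The polynomials $P_j,D_j,G_j$ do not involve $\omega_y$. The norms of $D_j,G_j,Q_j$ are at most $e^{CK}$, and $|Q_j|_1\ge1$. Put $\Pi=\prod_{z\in Y'}\omega_z$. For $l\ne j$, the homogeneous parts of top degree of $P_j$ and of $D_lG_j-D_jG_l$ are, respectively,
\begin{equation}\label{top}
-g\sum_{z\in Y'}t_j(z)\frac{\Pi}{\omega_z}\qquad\text{and}\qquad(\tilde\eps_j-\tilde\eps_l)\Pi^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: their squares do not cancel.}
For a set $J$ of $k\le K$ indices and signs $(a_j)_{j\in J}$, consider
\[
F=\sum_{j\in J}a_jP_j^2\prod_{l\in J\setminus\{j\}}Q_l^2 .
\]
Its total degree is at most $CK$, and its degree in $\omega_y$ is at most $2k-2$. Fix $j\in J$, substitute $\omega_y=G_j/D_j$, and multiply by $D_j^{2k-2}$. The result is a polynomial of norm at most $e^{CK^2}|F|_1$. Since the substitution annihilates $Q_j$, this polynomial equals
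\[
a_jP_j^2\prod_{l\in J\setminus\{j\}}(D_lG_j-D_jG_l)^2 .
\]
By \eqref{top}, for each $z\in Y'$ it has a coefficient of modulus $g^2t_j(z)^2\prod_{l\in J\setminus\{j\}}(\tilde\eps_j-\tilde\eps_l)^2$. Therefore
\[
|F|_1\ge e^{-CK^2}\max_{j\in J}\|t_j\|^2 .
\]

There are at most $(2|\Gamma|+1)^K\le e^{K^2/2}$ choices of $J$ and of the signs. Apply \eqref{remez} with $s=K^2$ to each $F$, and with $s=2K$ to each $Q_j$. Outside an event of probability $C|\Gamma|e^{-2K}$, we obtain $\|B_j^{-1}\|\le e^{CK}$ for all $j$, together with
\begin{equation}\label{rat}
\Big|\sum_{j\in J}a_j\frac{P_j^2}{Q_j^2}\Big|\ge e^{-CK^3}\max_{j\in J}\|t_j\|^2
\end{equation}
for all these choices. Summed over $y$, the exceptional probabilities are less than $e^{-K}$.

\smallskip\noindent\emph{Step 3: return to the eigenfunctions.}
Let $\psi$ be a normalized eigenfunction of $H_\Gamma$ with eigenvalue $\eps$. Assume that $u=\car_Y\psi$ has norm at most $\zeta=e^{-K^4}$. From
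\[
(H_{\Gamma\setminus Y}-\eps)\car_{\Gamma\setminus Y}\psi=-T^*u
\]
we get an index $j$ such that $|\eps-\tilde\eps_j|\le C\zeta$ and
\[
\car_{\Gamma\setminus Y}\psi=b\tilde\varphi_j-R_j(\eps)T^*u,\qquad b^2=1+O(e^{CK}\zeta).
\]
In particular, orthogonal eigenfunctions give distinct indices. The eigenvalue equation on $Y$ reads $(H_Y-\eps-TR_j(\eps)T^*)u=-bt_j$. The matrix on the left differs from $B_j$ by $O(e^{CK}\zeta)$. Hence $u=-bB_j^{-1}t_j+O(e^{CK}\zeta)\|u\|$, which gives
\[
\|u\|\le e^{CK}\|t_j\|,\qquad \psi(y)^2=P_j^2/Q_j^2+O(e^{CK}\zeta)\|u\|^2 .
\]
Apply this to $\psi_1,\dots,\psi_k$ and use \eqref{rat}. We find
\[
\Big|\sum_ia_i\psi_i(y)^2\Big|\ge\big(e^{-CK^3}-e^{CK-K^4}\big)\max_i\|\car_Y\psi_i\|^2 .
\]
For $K$ large, this implies the lemma.
\end{proof}

We can now exclude operators that have a small diagonal and locally a small rank.

\begin{Le}\label{Lstep}
Assume (Loc). Let $K$ be a large integer with $g\ge e^{-K}$, let $\Gamma$ be a $K^{10}$-box, and let $x\in\Gamma$. With probability at least $1-2e^{-K}$, every $A\in\cA(\Gamma)$ such that
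\begin{equation}\label{stephyp}
\sum_{y\in\Gamma\cap\Lambda_{3K^{10}}(x)}\|A\delta_y\|^2\le\frac K2,\qquad\max_{y\in\Gamma\cap\Lambda_{K^{10}}(x)}|A(y,y)|\le e^{-K^9}
\end{equation}
satisfies $\|A\delta_x\|\le2e^{-K}$.
\end{Le}

\begin{proof}
Apply Lemma~\ref{Ltransfer} with $\ell=K^{10}$, and Lemma~\ref{Ltails} to the resulting box $\Gamma'$. Assume also that $\Theta_{\Gamma'}(y,z)\le e^{-\mu|y-z|/2}$ for $|y-z|\ge K^4$. These three events hold together with the stated probability.

Suppose that $A$ satisfies \eqref{stephyp} and $\|A\delta_x\|>2e^{-K}$. Then $A'$ is a signed sum of the projections onto eigenfunctions $\psi_1,\dots,\psi_k$ of $H_{\Gamma'}$, with $k\le K$. As $\|A'\delta_x\|\ge e^{-K}$, we may assume $|\psi_1(x)|\ge e^{-2K}$.

We use the standard cone argument (see e.g.\ \cite{LZ}). Let $\mathbf e$ be the unit vector along the first axis that points from $x$ toward the more distant face of $\Gamma'$. Suppose that $z$ and $z+\mathbf e$ lie in $\Gamma'$. The eigenvalue equation at $z+\mathbf e$ provides $z'\in\Gamma'$ such that
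\[
|z'-z|\le2,\qquad(z'-z)\cdot\mathbf e\ge1,\qquad|\psi_1(z')|\ge cg|\psi_1(z)| .
\]
Starting from $x$, iterate this $3K^6$ times. The points obtained lie in $\Gamma'\cap\Lambda_{K^{10}}(x)$ and have distinct first coordinates. At each of them, $|\psi_1|\ge e^{-4K^7}$.

Since $K(2K^5+1)<3K^6$, one of these points, say $y$, is at distance more than $K^5$ from the centers of all the $\psi_i$. At its center, $|\psi_i|\ge|\Gamma'|^{-1/2}$. The bound on $\Theta_{\Gamma'}$ thus gives $\|\car_{Y_y}\psi_i\|\le e^{-K^4}$ for all $i$. By Lemma~\ref{Ltails},
\[
|A(y,y)|\ge e^{-K^4-8K^7}-e^{-cK^{10}}>e^{-K^9}.
\]
This contradicts \eqref{stephyp}.
\end{proof}

\subsection{The proof of Theorem~\ref{Tprof}}\label{Sind}

We remove the rank condition by an induction on scales. Set
\[
u_\Gamma(x,K)=\max\big\{\|A\delta_x\|^2;\ A\in\cA(\Gamma),\ |A(y,y)|\le e^{-K^9}\text{ on }\Gamma\cap\Lambda_{4K^{10}}(x)\big\}.
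\]
This variable takes values in $[0,1]$ and depends only on the potential in $\Gamma$. Let $\bar u(K)$ be the supremum of $\E\,u_\Gamma(x,K)$ over all $K^{10}$-boxes $\Gamma$ and all $x\in\Gamma$. The induction hypothesis is
\begin{equation}\label{ind}
\bar u(K)\le K^{-201d^2}.
\end{equation}

\smallskip\noindent\emph{The initial scale.}
Let $K_0=\lceil\log(1/g)\rceil$. Let $\psi$ be an eigenfunction that maximizes $\psi(x)^2$, and put $\theta=1-\psi(x)^2$. If $\theta<1/4$ and $a_\psi\ne0$, then $|A(x,x)|\ge1-2\theta>1/2$. If $a_\psi=0$, then $\|A\delta_x\|^2\le\theta$. In all cases, therefore, $u_\Gamma(x,K_0)\le4\theta$. Moreover,
\[
\theta\le1-\sum_\varphi\varphi(x)^4=\sum_{y\ne x}\sum_\varphi\varphi(x)^2\varphi(y)^2\le\sum_{y\neq x}\Theta_\Gamma(x,y).
\]
By \eqref{strong}, $\bar u(K_0)\le Cg^c$. Choose $g_0\le g_1$ so small that, for $g\le g_0$, the integer $K_0$ is large and satisfies \eqref{ind}.

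\smallskip\noindent\emph{The induction step.}
Assume \eqref{ind} for some $K\ge K_0$, and let $K'=K^{20d}$. We claim that
\begin{equation}\label{next}
\bar u(K')\le e^{-K}.
\end{equation}
For $K$ large, this implies \eqref{ind} for $K'$.

Let $\Gamma$ be a $K'^{10}$-box, $x\in\Gamma$ and $S=\Gamma\cap\Lambda_{3K'^{10}}(x)$. Note that $|S|\le K^{201d^2}$. For $y\in S$, the set $\Gamma_y=\Gamma\cap\Lambda_{12K^{10}}(y)$ is a $K^{10}$-box. So
\[
Z=\sum_{y\in S}u_{\Gamma_y}(y,K)
\]
satisfies $\E Z\le1$. Split this sum into $k=(25K^{10})^d$ parts, according to the class of $y$ modulo $25K^{10}$. Each part $Z'$ is a sum of independent variables with values in $[0,1]$, so $\E e^{Z'}\le e^{2\E Z'}\le e^2$. By convexity, $\E e^{Z/k}\le e^2$. Therefore
\[
\P(Z>K'/4)\le e^{2-K'/(4k)}\le e^{-K^2}.
\]

Assume that $Z\le K'/4$, that the conclusion of Lemma~\ref{Ltransfer} holds with $\ell=4K^{10}$ at every $y\in S$, and that the conclusion of Lemma~\ref{Lstep} holds at $x$ with parameter $K'$. Let $A$ be any operator allowed in the definition of $u_\Gamma(x,K')$. For $y\in S$, the diagonal of its reduction to $\Gamma_y$ is bounded on $\Gamma\cap\Lambda_{4K^{10}}(y)$ by $e^{-K'^9}+e^{-cK^{10}}\le e^{-K^9}$. Hence
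\[
\|A\delta_y\|^2\le u_{\Gamma_y}(y,K)+3e^{-cK^{10}} .
\]
The sum over $y\in S$ is at most $Z+1\le K'/2$. Lemma~\ref{Lstep} then gives $\|A\delta_x\|\le2e^{-K'}$. Consequently,
\[
\bar u(K')\le4e^{-2K'}+e^{-K^2}+K^{201d^2}e^{-cK^{10}}+2e^{-K'},
\]
which proves \eqref{next}.

\smallskip\noindent\emph{Conclusion.}
Let $K$ be the first scale of the induction with $K\ge\log^2n$. For $L$ large, $K'\le\log^{800d^2}n$, and $\Lambda$ is a $K'^{10}$-box. Suppose that some nonzero $A\in\cA(\Lambda)$ has its whole diagonal bounded by $e^{-K'^9}$. Then $\sum_xu_\Lambda(x,K')\ge\tr A^2\ge1$. By \eqref{next}, this event has probability at most $ne^{-K}$. Theorem~\ref{Tprof} follows with $C_0=7200d^2$.\qed

\subsection{The dilute regime}

Let $K=\lceil\log^2n\rceil$, and define the \emph{load} of $\sigma$ as
\[
\max_{x\in\Lambda}\ \sum_{y\in\Lambda\cap\Lambda_{3K^{10}}(x)}\rho_\sigma(y).
\]

\begin{Le}\label{Lthin}
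Assume (Loc). With probability tending to $1$, \eqref{sep} holds for all distinct $\sigma,\sigma'$ of load at most $K/4$.
\end{Le}

\begin{proof}
Apply Lemma~\ref{Lstep} to $\Lambda$ at every point. The operator
\[
A=\sum_i(\car_\sigma(i)-\car_{\sigma'}(i))|\varphi_i\rangle\langle\varphi_i|
\]
satisfies $\|A\delta_y\|^2\le\rho_\sigma(y)+\rho_{\sigma'}(y)$. If \eqref{sep} failed, then \eqref{stephyp} would hold for all $x$. We would get $1\le\tr A^2\le4ne^{-2K}$, which is false for $L$ large.
\end{proof}

\section{The enhanced Wegner and Minami estimates for many-body levels}\label{SWM}

We now assume (A) or (B), and fix a number $B>0$. Constants may also depend on $g$, $\alpha$ and $B$.

\subsection{The one-particle spectrum}

\begin{Le}\label{Lgood}
With probability tending to $1$:
\begin{description}
\item[(G1)] the eigenvalues of $H_\Lambda$ are at least $n^{-3}$ apart;
\item[(G2)] $\Theta_\Lambda(x,y)\le e^{-\mu|x-y|/2}$ whenever $|x-y|\ge\log^2n$;
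\item[(G3)] $|n^{-1}\tr e^{itH_\Lambda}|\le1-c\min(1,t^2)$ whenever $|t|\le n^{11}$.
\end{description}
\end{Le}

\begin{proof}
(G1) follows from \eqref{gap}, and (G2) from (Loc). The empirical distribution of the $\eps_i$ is supported in a fixed interval. Its variance is at least $g^2$, as one sees from the off-diagonal entries of $H_\Lambda$. This gives (G3) for $|t|\le t_0$, with some constant $t_0>0$.

For $t_0\le|t|\le n^{11}$, partition $\Lambda$ into boxes $\Gamma_k$ with sides between $\log^3n$ and $3\log^3n$. For $x\in\Gamma_k$, Duhamel's formula gives
\[
|\langle\delta_x,(e^{itH_\Lambda}-e^{itH_{\Gamma_k}})\delta_x\rangle|\le C|t|\sum_{z\in\Lambda\setminus\Gamma_k}\Theta_\Lambda(x,z).
\]
Under (G2), this is $o(1)$ except at the $o(n)$ sites within distance $\log^2n$ of another box. Thus, uniformly in $t$,
\[
n^{-1}\tr e^{itH_\Lambda}=n^{-1}\sum_k\tr e^{itH_{\Gamma_k}}+o(1).
\]
By (W), the expectation of the main term is the Fourier transform of a probability density that is uniformly bounded and supported in a fixed interval. Its modulus is therefore at most $1-c$ for $|t|\ge t_0$. The summands are independent. By Hoeffding's inequality, a deviation of size $c/4$ has probability at most $4\exp(-c'n/\log^{3d}n)$. Since the main term is uniformly Lipschitz in $t$, a union bound over a grid of mesh $1/n$ proves (G3).
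\end{proof}

If $x_i$ denotes the center of $\varphi_i$, then (G2) implies
\begin{equation}\label{decay}
|\varphi_i(y)|\le\sqrt n\,e^{-\mu|y-x_i|/2}\quad\text{for }|y-x_i|\ge\log^2n.
\end{equation}

\subsection{The weight of an interval}

Fix a potential that satisfies (G1)--(G3). For $|\beta|\le B$, set
\[
p_i=\frac1{1+e^{\beta\eps_i-\lambda}},\qquad \bar E(\beta)=\sum_ip_i\eps_i,
\]
where $\lambda$ is determined by $\sum_ip_i=N$. The ratios $p_i/(1-p_i)$ are all comparable, so
\[
p_i\asymp p_i(1-p_i)\asymp N/n .
\]
Let $P_*$ be the law of the random set $\sigma$ that contains each $i$ independently with probability $p_i$. The $\eps_i$ are bounded and have variance at least $g^2$. Hence both eigenvalues of the covariance matrix of $(|\sigma|,E_\sigma)$ are of order $N$.

Let $\gamma(u)$ be the value at $(N,u)$ of the Gaussian density on $\R^2$ with the mean and covariance of $(|\sigma|,E_\sigma)$. For an energy $E$ such that
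\begin{equation}\label{adm}
|E-\bar E(\beta)|\le B\sqrt N,
\end{equation}
define
\begin{equation}\label{Delta}
\pi_E=e^{\lambda N-\beta E}\prod_i(1-p_i),\qquad\Delta=\gamma(E)/\pi_E .
\end{equation}

\begin{Le}\label{Lcount}
Uniformly over intervals $J\subset[E-2/n,E+2/n]$ with $|J|\ge n^{-10}$,
\begin{equation}\label{count}
\#\{\sigma;\ |\sigma|=N,\ E_\sigma\in J\}=(1+o(1))\,\Delta|J| .
\end{equation}
Moreover $\Delta\ge e^{cN}$, and each $\sigma$ counted in \eqref{count} satisfies $P_*(\sigma)\ge c/(N\Delta)$.
\end{Le}

\begin{proof}
For $|\theta|\le\pi$ and $|t|\le n^{11}$, we have
\[
\sum_i\big(1-\cos(\theta+t\eps_i)\big)\ge cn\min(1,\theta^2+t^2).
\]
This is clear if $2|t|\|H_\Lambda\|\le|\theta|$, and it follows from (G3) otherwise. We also have $|1-p+pe^{ia}|\le e^{-p(1-p)(1-\cos a)}$. So, in this range, the characteristic function of $(|\sigma|,E_\sigma)$ is bounded by $\exp(-cN\min(1,\theta^2+t^2))$.

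For $|\theta|+|t|\le N^{-2/5}$, Taylor's formula shows that it equals the Gaussian characteristic function times $1+O(N^{-1/5})$. Since $N\ge n^\alpha$, the difference of the two characteristic functions has $L^1$ norm $o(1/N)$ on $[-\pi,\pi]\times[-n^{11},n^{11}]$. Let $h$ be an integrable function whose Fourier transform is supported in $[-n^{11},n^{11}]$. Fourier inversion gives
\[
\sum_{|\sigma|=N}P_*(\sigma)h(E_\sigma)=\int h\gamma+o(\|h\|_{L^1}/N).
\]
The Beurling--Selberg functions \cite{Va} are functions $h_\pm$ of this type with $h_-\le\car_J\le h_+$ and $\|h_\pm-\car_J\|_{L^1}\le Cn^{-11}$. We have $\gamma\le C/N$ everywhere. By \eqref{adm}, $\gamma=(1+o(1))\gamma(E)\asymp1/N$ on $J$. Hence
\[
P_*(|\sigma|=N,\ E_\sigma\in J)=(1+o(1))\gamma(E)|J| .
\]
Each $\sigma$ in this event has probability $\pi_Ee^{-\beta(E_\sigma-E)}=(1+o(1))\pi_E$. This proves \eqref{count} and the lower bound on $P_*(\sigma)$. Finally, $P_*(\sigma)\le\prod_i\max(p_i,1-p_i)\le e^{-cN}$, which gives the bound on $\Delta$.
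\end{proof}

\subsection{Regular levels and regular pairs}

Set
\[
\bar\rho=\sum_ip_i\varphi_i^2,\qquad v=\sum_ip_i(1-p_i)\sum_x\varphi_i(x)^4 .
\]
By \eqref{decay} and the Cauchy--Schwarz inequality, $v\ge cN\log^{-2d}n\ge n^{\alpha/2}$.

Call $\sigma$ \emph{regular} if $\big|\|\rho_\sigma-\bar\rho\|-\sqrt v\big|\le v^{1/4}$. In regime (B), we require in addition that its load be at most $K/5$, with $K=\lceil\log^2n\rceil$. Call a pair $(\sigma,\sigma')$ \emph{regular} if $\big|\|\rho_\sigma-\rho_{\sigma'}\|-\sqrt{2v}\big|\le v^{1/4}$. For a regular pair of regular sets, polarization gives
\begin{equation}\label{orth}
\|\rho_\sigma-\bar\rho\|^2=v+O(v^{3/4}),\qquad\langle\rho_\sigma-\bar\rho,\rho_{\sigma'}-\bar\rho\rangle=O(v^{3/4}).
\end{equation}

We recall Talagrand's inequality \cite{Ta}. A nonnegative, convex, $1$-Lipschitz function of independent $[0,1]$-valued variables deviates from its $L^2$ norm by more than $s$ with probability at most $Ce^{-cs^2}$. The matrix $(\varphi_i(x)^2)_{x,i}$ is doubly stochastic, so its norm is $1$. The inequality therefore applies to $\|\rho_\sigma-\bar\rho\|$ and to $\|\rho_\sigma-\rho_{\sigma'}\|/\sqrt2$, both of which have $L^2$ norm $\sqrt v$.

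In regime (B), each sum in the definition of the load is, under $P_*$, a sum of independent $[0,1]$-valued variables. Its mean is at most $CK^{10d}N/n\le1$. So it exceeds $K/5$ with probability at most $e^{2-K/5}$. Altogether,
\begin{equation}\label{irr}
P_*(\sigma\text{ is irregular})\le e^{-c\log^2n},\qquad P_*^{\otimes2}(\text{the pair is irregular})\le Ce^{-c\sqrt v}.
\end{equation}

\subsection{The estimates on the scale of the level spacing}

Put $\eta=n^{-10}$ and $w=n^{-2}$. Let $\xi$ be a standard Gaussian vector in $\R^\Lambda$ and let $U$ be uniform in $[-w,w]$, with $\omega,\xi,U$ independent. Define
\begin{equation}\label{noise}
\omega'=\omega+\eta\xi-\frac UN\car,\qquad\text{so that}\qquad E_\sigma(\omega')=E_\sigma(\omega+\eta\xi)-U\quad\text{if }|\sigma|=N.
\end{equation}
Since $\nu$ has bounded variation, a translation by $z\in\R^\Lambda$ changes the law of $\omega$ by at most $C\sum_x|z_x|$ in total variation. Hence the laws of $\omega'$ and of $\omega+\eta\xi$ are at total variation distance $o(1)$ from the law of $\omega$.

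Let $\cG$ be the event that $\|\xi\|\le n$ and that the potential $\omega+\eta\xi$ satisfies the conclusion of Theorem~\ref{Tprof} in regime (A), or of Lemma~\ref{Lthin} in regime (B). Then $\P(\cG)\to1$. By Markov's inequality, there is a sequence $\delta_L\to0$ such that, with probability tending to $1$,
\begin{description}
\item[(G4)] $\P(\cG\,|\,\omega)\ge1-\delta_L$.
\end{description}

Call a deterministic sequence $(\omega,\beta,E)$, indexed by $L$, \emph{admissible} if $\omega$ lies in the support of its law and satisfies (G1)--(G4), $|\beta|\le B$, and \eqref{adm} holds. Fix such a sequence. Until the end of Section~\ref{Sinv}, probabilities refer only to the auxiliary variables. Quantities written without an argument, as well as regularity, refer to the fixed $\omega$. For $|\sigma|=N$, set
\[
X_\sigma=\Delta\,(E_\sigma(\omega')-E),\qquad\Xi=\sum_{\sigma}\delta_{X_\sigma},\qquad\Xi^{\rm reg}=\car_\cG\sum_{\sigma\text{ regular}}\delta_{X_\sigma}.
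\]

\begin{Pro}\label{PWM}
Let $I$ be a bounded interval.
\begin{enumerate}
\item {\rm(Wegner estimate)} $\E\,\Xi^{\rm reg}(I)\to|I|$ and $\P(\Xi(I)\ne\Xi^{\rm reg}(I))\to0$.
\item {\rm(Minami estimate)} $\limsup\E\big[\Xi^{\rm reg}(I)(\Xi^{\rm reg}(I)-1)\big]\le|I|^2$.
\item With probability tending to $1$, any two distinct sets $\sigma,\sigma'$ with $X_\sigma,X_{\sigma'}\in I$ form a regular pair.
\end{enumerate}
\end{Pro}

\begin{proof}
On the ball of center $\omega$ and radius $2n\eta$, the one-particle eigenvalues remain $n^{-3}/2$ apart. The second derivative of $E_\sigma$ in the direction $z\in\R^\Lambda$ is
\[
2\sum_{i\in\sigma,\ j\notin\sigma}\frac{\langle\varphi_i,z\varphi_j\rangle^2}{\eps_i-\eps_j}.
\]
Therefore, for all $\tilde\omega$ in this ball and all $\sigma$,
\begin{equation}\label{smooth}
\|\nabla^2E_\sigma(\tilde\omega)\|\le4n^3,\quad\|\rho_\sigma(\tilde\omega)-\rho_\sigma\|\le8n^{-6},\quad|E_\sigma(\tilde\omega)-E_\sigma|\le n^{-8}.
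\end{equation}

\smallskip\noindent\emph{One level.}
Let $\cW_\pm=\{\sigma;\ |\sigma|=N,\ |E_\sigma-E|\le w\pm2n^{-8}\}$. By Lemma~\ref{Lcount} and \eqref{irr},
\begin{equation}\label{window}
\#\cW_\pm=(1+o(1))\,2w\Delta,\qquad\#\{\sigma\in\cW_+\text{ irregular}\}=o(w\Delta).
\end{equation}
Condition on $\xi$, with $\|\xi\|\le n$, and average over $U$. The probability that $X_\sigma\in I$ is at most $|I|/(2w\Delta)$. It equals this value for $\sigma\in\cW_-$, and it vanishes for $\sigma\notin\cW_+$. Since $\cG$ does not depend on $U$, this proves (1).

For $\sigma\ne\sigma'$ in $\cW_+$, let $f(\cdot)=E_\sigma(\cdot)-E_{\sigma'}(\cdot)$. The same averaging gives
\begin{equation}\label{pair}
\P(\cG,\ X_\sigma\in I,\ X_{\sigma'}\in I)\le\frac1{2w\Delta}\,\E\big[\car_\cG\,(|I|-\Delta|f(\omega+\eta\xi)|)_+\big].
\end{equation}

\smallskip\noindent\emph{Regular pairs.}
Let $b=\eta\|\nabla f(\omega)\|$ and $b_+=\eta(\sqrt{2v}+v^{1/4})$. For a regular pair, $(1-o(1))b_+\le b\le b_+$. Let $t$ be the component of $\xi$ along $\nabla f(\omega)$, and condition on the orthogonal component. On the interval of values of $t$ where $\|\xi\|\le n$, \eqref{smooth} gives
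\[
f(\omega+\eta\xi)=f(\omega)+bt+O(\eta n^{-5}),\qquad\partial_tf(\omega+\eta\xi)=(1+o(1))b .
\]
Where the integrand in \eqref{pair} is nonzero, we have $|t|\le n$ and $t=-f(\omega)/b+O(n^{-5})$. There, $\Phi'(t)=(1+o(1))\Phi'(f(\omega)/b)$. Changing variables from $t$ to $f$, we bound the expectation in \eqref{pair} by
\[
(1+o(1))\frac{|I|^2}{\Delta}\,\frac1{b_+}\Phi'\Big(\frac{E_\sigma-E_{\sigma'}}{b_+}\Big).
\]
Cover $[E-2w,E+2w]$ by adjacent intervals of length $\eta=o(b_+)$, and apply \eqref{count} to each. Comparison with an upper Riemann sum gives, uniformly in $\sigma$,
\[
\sum_{\sigma'\in\cW_+}\frac1{b_+}\Phi'\Big(\frac{E_\sigma-E_{\sigma'}}{b_+}\Big)\le(1+o(1))\Delta .
\]
By \eqref{window}, the sum of \eqref{pair} over all regular pairs is at most $|I|^2+o(1)$.

\smallskip\noindent\emph{Irregular pairs.}
Let $\sigma\ne\sigma'$ be regular sets. On $\cG$, there is a site $x$ with $|\partial_xf(\omega+\eta\xi)|\ge\kappa$. In regime (B), we use here that both loads remain below $K/4$, by \eqref{smooth}.

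Fix $x$ and the coordinates of $\xi$ other than $\xi_x$. Under the constraint $\|\xi\|\le n$, the variable $\omega_x+\eta\xi_x$ ranges over an interval of length less than $1$. Its density is at most $1/\eta$. Cut this interval into at most $17n^3/\kappa$ pieces of length at most $\kappa/(16n^3)$. If $|\partial_xf|\ge\kappa$ at a point of a piece, then $|\partial_xf|\ge\kappa/2$ on the whole piece, by \eqref{smooth}. The part of such a piece where $|f|\le s$ has length at most $4s/\kappa$. Summing over the pieces and over $x$, we get
\[
\P(\cG,\ |f(\omega+\eta\xi)|\le s)\le n^C\kappa^{-2}s .
\]
By Lemma~\ref{Lcount} and \eqref{irr}, there are at most $CN^2\Delta^2e^{-c\sqrt v}$ irregular pairs in $\cW_+$. Take $s=|I|/\Delta$. The sum of \eqref{pair} over the irregular pairs of regular sets is then at most
\[
|I|^2n^C\kappa^{-2}e^{-c\sqrt v}.
\]
This tends to $0$, because $v\ge n^{\alpha/2}$ and $\kappa=\exp(-\log^{C_0}n)$. Together with the estimate for regular pairs, it proves (2). Together with (1), it proves (3).
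\end{proof}

\section{Applications to level statistics: proofs}\label{Sappl}

\subsection{Identification of the limit}\label{Sinv}

Correlations of more than two levels need not be estimated. We show instead that every limit process is invariant under independent displacements of its points. The link between this invariance and Poisson processes is classical \cite{Do,Li}. It was used in \cite{BL} to identify an extremal process.

\begin{Pro}\label{Ppoisson}
For every admissible sequence, $\Xi$ converges in law to the Poisson process of intensity $1$.
\end{Pro}

\begin{proof}
By Proposition~\ref{PWM}, the processes $\Xi$ are tight and the variables $\Xi^{\rm reg}(I)$ are bounded in $L^2$. So every subsequential limit $\Xi_\infty$ satisfies, for all bounded intervals $I$,
\begin{equation}\label{var}
\E\,\Xi_\infty(I)=|I|,\qquad\operatorname{Var}\Xi_\infty(I)\le|I| .
\end{equation}

Fix $\tau>0$. Let $\xi'$ be an independent copy of $\xi$, and put $\eta'=\tau/(\Delta\sqrt v)$. Replace $(\xi,U)$ by
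\[
\big(\xi+(\eta'/\eta)\xi',\ U+\eta'\langle\bar\rho,\xi'\rangle\big).
\]
Since $\eta'$ is smaller than any power of $1/n$, this changes the law of $(\xi,U)$ by $o(1)$ in total variation. The new points $X_\sigma'$ therefore have the same limit $\Xi_\infty$ along the subsequence. When $\|\xi\|,\|\xi'\|\le n$, the mean value theorem and \eqref{smooth} give, uniformly in $\sigma$,
\begin{equation}\label{move}
X'_\sigma=X_\sigma+\tau Z_\sigma+O(\tau n^{-5}),\qquad Z_\sigma=v^{-1/2}\langle\rho_\sigma-\bar\rho,\xi'\rangle .
\end{equation}
The Gaussian family $(Z_\sigma)$ is independent of $(X_\sigma)$.

Fix $R>0$. The number of $\sigma$ with $|X_\sigma|\le R$ is tight. By Proposition~\ref{PWM} and \eqref{orth}, with probability tending to $1$, the covariance matrix of the corresponding $Z_\sigma$ differs from the identity by $o(1)$ in each entry. So these points receive asymptotically independent Gaussian displacements of variance $\tau^2$.

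Points coming from farther away are negligible. Let $I$ be a bounded interval, let $R$ be large, and assume $\|\xi\|,\|\xi'\|\le n$. If $X'_\sigma\in I$ and $|X_\sigma|>R$, then $\sigma\in\cW_+$ and $\tau|Z_\sigma|\ge R/2$. Average first over $U$. By \eqref{window} and Chebyshev's inequality, the expected number of such $\sigma$ is at most
\[
\frac{|I|}{2w\Delta}\sum_{\sigma\in\cW_+}\P(\tau|Z_\sigma|\ge R/2)\le C|I|\frac{\tau^2}{R^2}+o(1).
\]

Let $h\ge0$ be continuous with compact support. Let $k_\tau$ be the convolution of $1-e^{-h}$ with the centered Gaussian density of variance $\tau^2$. Letting first $L\to\infty$ and then $R\to\infty$, we obtain
\begin{equation}\label{laplace}
\E\exp\Big(-\int h\,d\Xi_\infty\Big)=\E\prod_{x\in\Xi_\infty}(1-k_\tau(x)).
\end{equation}

Now let $\tau\to\infty$, so that $\sup k_\tau\to0$. The Gaussian density of variance $\tau^2$ is the average of the uniform densities on $[-\tau a,\tau a]$, where $a>0$ has density $2a^2\Phi'(a)$. By \eqref{var} and Minkowski's inequality, $\int k_\tau\,d\Xi_\infty$ has mean $\int(1-e^{-h})$ and standard deviation $O(\tau^{-1/2})$. Hence the right side of \eqref{laplace} tends to $\exp(-\int(1-e^{-h}))$. This is the Laplace functional of the Poisson process.
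\end{proof}

\subsection{The proof of Theorem~\ref{Tlocal}}

The empirical distribution of the $\eps_i$ converges in probability to the density of states. So, for fixed $\beta$, the ratio $\bar E(\beta)/N$ converges in probability to a constant $\mathsf e(\beta)$. This constant is the mean of the density of states weighted by the Fermi function if $r>0$, and by $e^{-\beta\eps}$ if $r=0$. It tends to $\mathsf e_\mp(r)$ as $\beta\to\pm\infty$.

Choose $B$ such that $\mathsf e(B)<\lim E/N<\mathsf e(-B)$. With probability tending to $1$, the potential $\omega$ satisfies (G1)--(G4) and, by continuity, there is $\beta\in[-B,B]$ with $\bar E(\beta)=E$. Proposition~\ref{Ppoisson} applies to every sequence of such potentials, so its convergence is uniform over them.

When $\|\xi\|\le n$, the levels for $\omega$ and for $\omega'$ differ by at most $2n^{-2}$. By \eqref{count}, the density $D(E)$ computed for $\omega'$ is then $(1+o(1))\Delta$. Integrating over $\omega$, we obtain the conclusion of the theorem for the potential $\omega'$. The laws of $\omega'$ and $\omega$ differ by $o(1)$ in total variation, which completes the proof.\qed

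\subsection{The proof of Theorem~\ref{Tspace}}

We first show that $\E\,\mathcal P_\omega$ converges to the Poisson law. Choosing $t$ uniformly amounts to choosing a reference energy $E=m+\varsigma\Phi^{-1}(t)$, which is Gaussian with mean $m$ and variance $\varsigma^2\asymp N$.

As above, we may replace $\omega$ by $\omega'$. For $\|\xi\|\le n$, the values of $m$ and $\varsigma$ at $\omega'$ and at $\omega$ differ by $o(1)$. At a further cost $o(1)$ in total variation, we may therefore draw $E$ from the Gaussian law attached to $\omega$, independently of $(\xi,U)$.

Take $\beta=0$, so that $p_i=N/n$ and $\bar E(0)=m$. For $B$ large, \eqref{adm} holds with probability as close to $1$ as we wish. In this case $\pi_E=P_*(|\sigma|=N)/M$, and the conditional variance of the second coordinate in the Gaussian law defining $\gamma$ is $\varsigma^2$. Stirling's formula and \eqref{Delta} give
\[
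\Delta=(1+o(1))\frac M\varsigma\,\Phi'\Big(\frac{E-m}\varsigma\Big).
\]
Thus the unfolding map for $\omega'$, which is increasing, has derivative $(1+o(1))\Delta$ on $[E-1,E+1]$. Apply Proposition~\ref{Ppoisson} conditionally on $(\omega,E)$, and then let $B\to\infty$. This proves the convergence of $\E\,\mathcal P_\omega$.

It follows that the random laws $\mathcal P_\omega$ are tight. A translation by $a$ changes $\mathcal P_\omega$ by at most $|a|/M$ in total variation. Every limit in distribution of $\mathcal P_\omega$ is therefore a random stationary law whose mean is the Poisson law. The Poisson law is ergodic, hence extremal among stationary laws. So the limit equals it almost surely, which proves (1).

For (2), we may assume $0\le F\le1$. Given a point configuration, sum over its points in $[0,1)$ the value of $F$ at the $k$ spacings that follow the point. Points with fewer than $k$ successors are omitted. This functional is nonnegative, and it is continuous at almost every Poisson configuration. Its Poisson mean is the right side of \eqref{spacing}. Its mean under $\mathcal P_\omega$ is at most the left side, because each level falls in $[Mt,Mt+1)$ with probability at most $1/M$.

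By (1) and Fatou's lemma, the left side of \eqref{spacing} is at least the right side minus $o(1)$, in probability. The same argument applied to $1-F$ gives the opposite inequality.\qed

\subsection{The proof of Theorem~\ref{Tint}}

The hypotheses imply (B). Assume (G2), and set $\ell=N\log^2n$. Call $\sigma$ \emph{spread} if the centers $x_i$, $i\in\sigma$, are at mutual distances greater than $3\ell$.

By \eqref{decay}, each eigenfunction has half of its mass within distance $\ell$ of its center. So a cube of radius $3\ell$ contains at most $C\ell^d$ centers, counted with multiplicity. The proportion of sets of size $N$ that are not spread is therefore at most
\[
CN^2\ell^d/n=CN^{d+2}n^{-1}\log^{2d}n=o(1).
\]

For $x\ne y$, one has
\[
\|\mathbf n_x\mathbf n_y\Psi_\sigma\|^2=\sum_{i<j,\ i,j\in\sigma}\big(\varphi_i(x)\varphi_j(y)-\varphi_i(y)\varphi_j(x)\big)^2 .
\]
Suppose that $\sigma$ is spread and $W(x-y)\ne0$. Then each product on the right has a factor evaluated at distance at least $\ell$ from its center. Using \eqref{decay} and $M\le n^N$, we get
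\[
\|\mathbf W\Psi_\sigma\|\le n^Ce^{-\mu\ell/2}\le M^{-3}.
\]

Let $\mathbf P$ be the projection onto the span of the spread $\Psi_\sigma$, and let $\mathbf P^\perp=1-\mathbf P$. Then $\|\mathbf W\mathbf P\|\le M^{-5/2}$, so $\|\mathbf W-\mathbf P^\perp\mathbf W\mathbf P^\perp\|\le M^{-2}$. Every spread $\Psi_\sigma$ is an eigenvector of $\mathbf H_{\Lambda,N}+\mathbf P^\perp\mathbf W\mathbf P^\perp$, with eigenvalue $E_\sigma$.

The spectrum of $\mathbf H_{\Lambda,N}+\mathbf W$ is thus obtained from that of $\mathbf H_{\Lambda,N}$ in two steps. First, $o(M)$ levels are replaced by others. This alters only $o(M)$ of the $k$-tuples of consecutive spacings. Second, every level is moved by at most $M^{-2}$. This changes every unfolded spacing by $O(1/M)$. Neither step affects the weak limit of the empirical law of the $k$-tuples, and Theorem~\ref{Tspace} gives the result.\qed

\end{document}
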